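\documentclass{article}
\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pfaff}}
\begin{document}
\title{A short proof of the decomposition of global conformal invariants.}
\author{Claude}
\date{Autonomous unpublished manuscript}
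\maketitle

\begin{abstract}
We give a short, self-contained proof of Alexakis' theorem, conjectured by
Deser and Schwimmer: a Riemannian scalar whose integral is conformally
invariant is the sum of a local conformal invariant, a divergence and a
multiple of the Pfaffian.

The theorem follows from two exactness statements, one for the divergence and
one for the conformal variation. A bilinear form on the jets of the linearized
Weyl tensor turns the second statement into one of the same type as the first.
Both are then proven by counting indices.
\end{abstract}

\tableofcontents

\section{Introduction.}

Deser and Schwimmer \cite{ds} conjectured a description of all curvature
integrals that depend only on the conformal class of the metric. Alexakis
proved it in a series of papers beginning with \cite{a1} and in the monograph
\cite{abook}. The purpose of this paper is to prove the same theorem, in every
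even dimension, by a short and elementary argument. We first state the result,
then discuss earlier work and outline the proof.

\subsection{Formulation of the problem.}

Fix an even dimension $n=2m$. A {\it Riemannian invariant of weight $-n$} is a
linear combination of complete contractions
\begin{equation}\label{contr}
contr(\nabla^{(j_1)}R\otimes\dots\otimes\nabla^{(j_k)}R),
\qquad (j_1+2)+\dots+(j_k+2)=n,
\end{equation}
where $R$ is the curvature tensor. By Weyl's invariant theory, these are
exactly the isometry-invariant scalars $P(g)$ which are polynomial in the jets
of $g$ and in $(\det g)^{-1}$, and which satisfy $P(c^2g)=c^{-n}P(g)$ for
constants $c>0$. A {\it Riemannian vector field} is a linear combination of
similar contractions, with one free index and with $\sum(j_r+2)=n-1$.

\begin{definition}
Let $P(g)$ be a Riemannian invariant of weight $-n$. We call it a local
conformal invariant if $P(e^{2\phi}g)=e^{-n\phi}P(g)$ for all $g$ and $\phi$.
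We call $\int P(g)dV_g$ a global conformal invariant if, on every closed
$n$-manifold, it takes the same value at $g$ and at $e^{2\phi}g$ for all $g$
and $\phi$.
\end{definition}

Local conformal invariants and divergences give global conformal invariants.
So does the Chern-Gauss-Bonnet integrand $\Pf(g)$. The theorem says that these
three kinds of examples span all of them.

\begin{theorem}[Alexakis]\label{main}
If $\int P(g)dV_g$ is a global conformal invariant, then there are a local
conformal invariant $W(g)$, a Riemannian vector field $U^a(g)$ and a constant
$c$ such that
$$P(g)=W(g)+\nabla_aU^a(g)+c\cdot\Pf(g).$$
\end{theorem}

For $n=2$ the only contraction (\ref{contr}) is the scalar curvature, and the
theorem is trivial. From now on $n\ge4$.

\medskip
{\bf Earlier work:} Gilkey \cite{gilkey} treated integrals that do not depend
on the metric at all, and Branson, Gilkey and Pohjanpelto \cite{bgp} treated
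locally conformally flat metrics. Alexakis' proof of the general case is an
induction which removes the terms of $P(g)$ one class at a time. It rests on
his super divergence formula, on the Fefferman-Graham ambient metric, and on
several algebraic propositions with very long proofs. None of these is needed
here.

The work closest to ours is cohomological. Following \cite{bpb}, Boulanger
\cite{b1,b2} classified Weyl anomalies by descent equations, and he remarks in
\cite{b1} that this gives an algebraic proof of the conjecture. Boulanger,
Fran\c{c}ois and Lazzarini \cite{bfl} apply the same method directly to global
conformal invariants. Those papers work within the general theory of local BRST
cohomology. They use Brandt's reduction \cite{brandt}, a Weyl-covariant tensor
calculus \cite{b3}, the cohomology of $\mathfrak{gl}(n)$ and, to show that the
Euler term is the only solution with a non-trivial descent, general results
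from \cite{bbs}. We take two ideas from this line of work: to follow the
descent of $P(g)$ to its end, and to cancel the derivatives of the Schouten
tensor against the higher derivatives of the conformal factor. We use none of
the results just listed. The uniqueness of the Euler term comes instead from a
vanishing theorem, Proposition \ref{hard}, which we prove directly.

Some of our other tools also have known models. Proposition \ref{easy} is a
version of the covariant Poincar\'e lemma \cite{gilkey,anderson,bdk}. The
sequences (\ref{seqR}) and (\ref{seqW}) are dual to the first steps of the
Riemannian and conformal deformation complexes; see \cite{graham} for the role
of the latter in conformal invariant theory. The form in Lemma \ref{form} is an
instance of Shapovalov's contravariant form \cite{shap}. We prove what we need
of each. To our knowledge, Proposition \ref{hard} and its proof by duality are
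new.

\subsection{Outline of the argument.}

We consider spaces $\Omega_i^q$ of natural skew-symmetric $i$-tensors that
depend on the metric and, in an alternating way, on $q$ functions. They carry
two commuting differentials: the divergence, which lowers $i$, and the
conformal variation $\bs$, which raises $q$. The integrand $P$ lies in
$\Omega_0^0$.

\medskip
{\it Going down:} The hypothesis gives $\bs P=\Div T_1$. The divergence complex
is exact, so we can continue: $\bs T_1=\Div T_2$, $\bs T_2=\Div T_3$, and so on,
with $T_q\in\Omega_q^q$. The space $\Omega_m^m$ is one-dimensional. After
subtracting a multiple of the Pfaffian from $P$ we may assume that $T_m=0$.

\medskip
{\it Going up:} The differential $\bs$ is exact at $\Omega_q^q$ for $0<q<m$.
This lets us remove $T_{m-1},\dots,T_1$ in turn. The last step changes $P$ by a
divergence and leaves $\bs P=0$, which is the theorem.

\medskip
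{\it The two exactness statements:} It suffices to check both on leading terms.
There the divergence is a Koszul differential. Its homology is computed by a
finite-dimensional complex built from the Killing fields of $\RR^n$, and that
complex has no orthogonal invariants in the relevant degrees. The leading part
of $\bs$ reduces to the action of the special conformal vector fields on the
jets of the linearized Weyl tensor. The key point is that, in weights below
$n$, this action is {\it adjoint to differentiation} for a nondegenerate
bilinear form. So the second statement also becomes one about Koszul homology,
with conformal Killing fields in place of Killing fields.

\section{Conventions and background.}

\subsection{Conventions and classical facts.}

We write $V=\RR^n$, with coordinates $x_a$, standard basis $e_a$ and Euclidean
metric $g_0$, and we write $O$ for the full orthogonal group. Repeated indices
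are summed. All representations of $O$ below are direct sums of
finite-dimensional ones, so taking invariants commutes with taking homology.

Besides the standard identities for the curvature, the exactness of the Koszul
and polynomial de Rham complexes, and the Chern-Gauss-Bonnet theorem, we use
three classical facts.

\begin{enumerate}
\item[(F1)] (Weyl \cite{weyl}.) Every $O$-invariant tensor is a linear
combination of products of Kronecker deltas.
\item[(F2)] (See \cite{abp,epstein}.) The coordinates $x_a$ are normal for
$g=g_0+h$ if and only if $x_bh_{bc}=0$. In that case the Taylor coefficients of
$h$ at $0$ are universal polynomials in the components of the tensors
$\nabla^{(j)}R(0)$, and conversely. The partial derivatives of a function at
$0$ are its symmetrized covariant derivatives.
\item[(F3)] (Liouville.) The Killing fields of $g_0$ form the space
$\fe\cong V\oplus\Lambda^2V$ of translations and rotations. The conformal
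Killing fields form the space $\fc\cong V\oplus\Lambda^2V\oplus\RR\oplus V$,
spanned by $\fe$, the dilation and the fields
\begin{equation}\label{Xa}
X_a=\tfrac12|x|^2\partial_a-x_ax_c\partial_c,\qquad \cL_{X_a}g_0=-2x_ag_0.
\end{equation}
\end{enumerate}

We will use the following remark three times.

\begin{lemma}\label{lead}
Suppose that a complex $(C,d)$ has an auxiliary grading with finitely many
values, and that $d=d'+d''$, where $d'$ preserves this grading and $d''$ raises
it. Then $d'$ is a differential. If $d'$ is exact at some term of the complex,
so is $d$.
\end{lemma}

{\it Proof:} The lowest-order part of $d^2=0$ is $(d')^2=0$. If $dT=0$, the
lowest-order part of $T$ is $d'$-closed, so it equals $d'U$ with $U$ of the same
order. Replace $T$ by $T-dU$ and repeat. $\Box$

\subsection{Background: The algebra of jets.}

Let $S=\RR[\xi_1,\dots,\xi_n]$, let $\fm\subset S$ be the ideal generated by the
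$\xi_a$, and put $D_a=\partial/\partial\xi_a$. We call the degree in $\xi$ the
{\it weight}, and indicate it by a subscript. Elements $u\in S$ and
$t\in S\otimes\Sym^2V$ act on functions $\phi$ and on symmetric $2$-tensors $h$
by
$$\langle u,\phi\rangle=u(\partial)\phi(0),\qquad
\langle t,h\rangle=t_{bc}(\partial)h_{bc}(0).$$
Under these pairings $\xi_a$ is the transpose of $\partial_a$, and $D_a$ is the
transpose of $x_a$. Write $\tr t=t_{bb}$, and define two $S$-modules:
$$\cR=\{t\in S\otimes\Sym^2V:\ \xi_bt_{bc}=0\},\qquad
\cW=\{t\in\cR:\ \tr t=0\}.$$
Thus $\cR$ is the annihilator of all tensors $\cL_Yg_0$, and $\cW$ is the
annihilator of all tensors $\cL_Yg_0+fg_0$. The next lemma says that $\cR$ and
$\cW$ are spanned by the derivatives of the linearized Riemann and Weyl tensors.
It is well known, and we include a proof in the Appendix.

\begin{lemma}\label{lin}
Let $\cN$ be the space of polynomial symmetric $2$-tensors $h$ with
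$x_bh_{bc}=0$.
\begin{enumerate}
\item[(a)] The pairing between $\cR$ and $\cN$ is perfect in each degree.
\item[(b)] The $S$-module $\cR$ is generated by the components of the
linearized curvature tensor, which have weight $2$.
\item[(c)] The trace maps $\cR$ onto $\fm^2$. Its kernel $\cW$ is generated
over $S$ by $\cW_2$.
\end{enumerate}
\end{lemma}

Consider the algebra
$$\cB=\Sym\cR\otimes\Lambda\fm .$$
Let $\cB^q_w$ be its part of degree $q$ in $\fm$ and of total weight $w$. We
call the degree in $\cR$ the {\it curvature degree}.

Given a metric $g$, a point $p$ and an orthonormal frame at $p$, write
$g=g_0+h$ in the associated normal coordinates. Then $t\in\cR$ defines a number
$t(g)=\langle t,h\rangle$, and $u\in\fm$ defines the functional
$\langle u,\cdot\rangle$. In this way each $F\in\cB^q$ defines an alternating
$q$-linear expression $F_g(\phi_1,\dots,\phi_q)$. By (F2) and Lemma
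\ref{lin}(a), this identifies $\cB^q$ with the space of all such expressions
that are polynomial in the components of the tensors $\nabla^{(j)}R$ and
$\nabla^{(l)}\phi_r$, $l\ge1$. These tensors have weights $j+2$ and $l$,
respectively.

By Lemma \ref{lin}(b), the function $t(g)$ is a linear combination of
components of the $\nabla^{(j)}R$, whose linearization is $t$, plus terms at
least quadratic in the curvature. This has two consequences. First, covariant
differentiation is a derivation $\nabla_a$ of $\cB$, and for $t\in\cR$,
$u\in\fm$,
\begin{equation}\label{nabla}
\begin{split}
\nabla_at&=\xi_at+(\text{curvature degree}\ge2),\\
\nabla_au&=\xi_au+(\text{curvature degree}\ge1).
\end{split}
\end{equation}
Second, for every $h$ with $h(0)=0$, whether or not $x_bh_{bc}=0$, we have at
the origin and in the standard frame
\begin{equation}\label{first}
t(g_0+\epsilon h)=\epsilon\langle t,h\rangle+O(\epsilon^2).
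\end{equation}

\subsection{The divergence and the conformal variation.}

Elements of $\cB$ ignore constants added to the $\phi_r$, so we may normalize
$\phi_r(p)=0$. Our frame then remains orthonormal for $e^{2\tau\phi_r}g$. For
$F\in\cB^q$ define
\begin{equation}\label{defs}
(\bs F)_g(\phi_0,\dots,\phi_q)=\sum_{r=0}^q(-1)^r\frac{d}{d\tau}\Big|_{\tau=0}
F_{e^{2\tau\phi_r}g}(\phi_0,\dots,\widehat{\phi_r},\dots,\phi_q).
\end{equation}
The conformal transformation laws of $R$ and $\nabla$ show that $\bs$ maps
$\cB^q_w$ to $\cB^{q+1}_w$, and it commutes with $O$. Formula (\ref{defs}) is the
exterior derivative on the affine space of metrics $e^{2\phi}g$ with
$\phi(p)=0$. Hence $\bs$ is an odd derivation and $\bs^2=0$.

\begin{definition}
For $i,q\ge0$ let $\Omega_i^q=(\Lambda^iV\otimes\cB^q_{n-i})^O$. We let $\bs$ act
on the factor $\cB$, so that $\bs:\Omega_i^q\to\Omega_i^{q+1}$.
\end{definition}

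An element of $\Omega_i^q$ is a natural skew-symmetric contravariant $i$-tensor
$T_g(\phi_1,\dots,\phi_q)$. By (F1), it is a linear combination of partial
contractions. In particular, $\Omega_0^0$ is the space of Riemannian invariants
of weight $-n$, and $\Omega_1^0$ is the space of Riemannian vector fields.

The weight $n-i$ is chosen so that the tensor density $T_g\,dV_g$ is unchanged
by constant rescalings of $g$. Therefore $(\bs T)dV_g$ is obtained by applying
(\ref{defs}) to $T_g\,dV_g$, with no normalization of the $\phi_r$. The
divergence $\Div:\Omega_i^q\to\Omega_{i-1}^q$ is given in any coordinates by
$$(\Div T)^{a_2\dots a_i}=\nabla_aT^{aa_2\dots a_i}
=(\det g)^{-1/2}\,\partial_a\big((\det g)^{1/2}\,T^{aa_2\dots a_i}\big).$$
So on tensor densities it does not involve the metric, and
\begin{equation}\label{comm}
\Div\circ\Div=0,\qquad \bs\circ\Div=\Div\circ\,\bs .
\end{equation}

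\section{The two main claims, and the derivation of the theorem.}

\begin{proposition}\label{easy}
Let $i\ge1$ and $q\ge0$. If $T\in\Omega_i^q$ and $\Div T=0$, then $T=\Div U$ for
some $U\in\Omega_{i+1}^q$.
\end{proposition}

\begin{proposition}\label{hard}
Let $1\le q\le m-1$. If $T\in\Omega_q^q$ and $\bs T=0$, then $T=\bs U$ for some
$U\in\Omega_q^{q-1}$.
\end{proposition}

These are proven in Sections \ref{seceasy} and \ref{sechard}. We first show how
they imply the theorem.

\begin{definition}
A descent of $P\in\Omega_0^0$ is a sequence $T_q\in\Omega_q^q$, $0\le q\le m$,
with $T_0=P$ and $\bs T_q=\Div T_{q+1}$ for $0\le q<m$.
\end{definition}

\begin{lemma}\label{down}
If $\int P(g)dV_g$ is a global conformal invariant, then $P$ has a descent.
\end{lemma}

{\it Proof:} Moving all derivatives off $\phi$ by the Leibniz rule, we can write
$$(\bs P)(\phi)=\phi E+\Div\big(\phi J+T'(\phi)\big),\qquad
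E\in\Omega_0^0,\quad J\in\Omega_1^0,\quad T'\in\Omega_1^1 .$$
By hypothesis, the left side integrates to zero for every metric and every
$\phi$ on the sphere. Every jet of a metric occurs on the sphere, so $E=0$.
Taking $\phi=1$ now gives $\Div J=0$. By Proposition \ref{easy}, $J=\Div F$ with
$F\in\Omega_2^0$. Since $\Div(\phi F)^b=\phi J^b+F^{ab}\nabla_a\phi$ is
divergence-free, we get $\bs P=\Div T_1$, where
$T_1^b=(T')^b-F^{ab}\nabla_a\phi$ lies in $\Omega_1^1$.

Once $T_q$ has been found, with $q\ge1$, (\ref{comm}) gives
$\Div\bs T_q=\bs^2T_{q-1}=0$. Proposition \ref{easy} then provides $T_{q+1}$.
$\Box$

\begin{lemma}\label{up}
If $P$ has a descent with $T_m=0$, then $P=W+\Div U$, where $W$ is a local
conformal invariant and $U\in\Omega_1^0$.
\end{lemma}

{\it Proof:} Suppose that $T_{q+1}=\dots=T_m=0$, with $1\le q\le m-1$. Then
$\bs T_q=0$, so $T_q=\bs U$ by Proposition \ref{hard}. Replace $T_q$ by $0$ and
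$T_{q-1}$ by $T_{q-1}-\Div U$. By (\ref{comm}), the equations of a descent still
hold. We do this for $q=m-1,\dots,1$. Only the last step changes $T_0$, and it
produces $W=P-\Div U$ with $\bs W=0$. Finally,
$$\frac{d}{d\tau}\big[e^{n\tau\phi}W(e^{2\tau\phi}g)\big]
=e^{n\tau\phi}(\bs W)_{e^{2\tau\phi}g}(\phi)=0,$$
so $W$ is a local conformal invariant. $\Box$

\medskip
{\it Proof of Theorem \ref{main}:} An element of $\cB^m_m$ has $m$ factors from
$\fm$ and total weight $m$, so $\cB^m_m\cong\Lambda^mV$. By (F1),
$\Omega_m^m=(\Lambda^mV\otimes\Lambda^mV)^O$ is one-dimensional. It is spanned
by $\nabla\phi_1\wedge\dots\wedge\nabla\phi_m$.

By Lemma \ref{down}, $P$ has a descent $(T_q)$ and $\Pf$ has a descent
$(T'_q)$. We claim that $T'_m\ne0$. Otherwise Lemma \ref{up} would give
$\Pf=W+\Div U$. But $W$ vanishes on the round sphere, which is locally
conformally flat, whereas the integral of $\Pf$ over the sphere is not zero.

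Thus $T_m=c\,T'_m$ for some constant $c$. The sequence $(T_q-c\,T'_q)$ is a
descent of $P-c\cdot\Pf$ whose last term is zero, and Lemma \ref{up} completes
the proof. $\Box$

\section{The easier claim: Proof of Proposition \ref{easy}.}\label{seceasy}

\subsection{Technical tools: Koszul homology.}

By a {\it module} we mean an $S$-module with a compatible action of $O$. Tensor
products are taken over $\RR$, and $\xi_a$ acts on them by the Leibniz rule. The
{\it Koszul homology} $H_i(N)$ of a module $N$ is the homology of
$$\bd=\iota_a\otimes\xi_a:\ \Lambda^iV\otimes N\to\Lambda^{i-1}V\otimes N,$$
where $\iota_a$ is contraction with $e_a$. If $N$ is free over $S$, then
$H_i(N)=0$ for $i\ge1$.

\begin{lemma}\label{shift}
Let $0\to N'\to S\otimes U_1\to\dots\to S\otimes U_r\to N''\to0$ be an exact
sequence of modules, where the $U_j$ are representations of $O$. Then for every
module $N$ and every $i\ge1$ there is an $O$-equivariant isomorphism
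$$H_i(N'\otimes N)\cong H_{i+r}(N''\otimes N).$$
\end{lemma}

{\it Proof:} Each module $S\otimes U_j\otimes N$ is free. Indeed, the map
$u\otimes y\mapsto u\cdot(1\otimes y)$, for $u\in S$ and $y\in U_j\otimes N$,
differs from the identity by terms of lower degree in $S$, so it is bijective.
Tensor the given sequence with $N$ and split it into $r$ short exact sequences.
Their middle terms are free, so each connecting map
$H_{l+1}\to H_l$ with $l\ge1$ is an isomorphism. $\Box$

\medskip
We apply this lemma to three exact sequences:
\begin{gather}
0\to\fm\to S\to\RR\to0,\label{seqm}\\
0\to\cR\to S\otimes\Sym^2V\to S\otimes V\to\fe^*\to0,\label{seqR}\\
0\to\cW\to S\otimes\Sym^2_0V\to S\otimes V\to\fc^*\to0.\label{seqW}
\end{gather}
Here $\Sym^2_0V$ denotes the trace-free tensors. In (\ref{seqR}) and
(\ref{seqW}) the middle map is $t\mapsto\xi_bt_{bc}$, which has the stated
kernels by definition. Degree by degree, its transpose sends a polynomial vector
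field $Y$ to $\frac12\cL_Yg_0$, or to the trace-free part of this tensor. So the
cokernels are $\fe^*$ and $\fc^*$, and $\xi_a$ acts on them as the transpose of
$\partial_a$.

\begin{lemma}\label{count}
Let $U$ be a tensor product of $k$ factors, each equal to $\RR$, $V$ or
$\Lambda^2V$. Consider the $O$-equivariant maps
$\Lambda^qV\otimes U\to\Lambda^rV$. If $r>q+2k$, they all vanish. If $r=q+2k$,
they vanish unless every factor is $\Lambda^2V$, and in that case they are
multiples of the wedge product.
\end{lemma}

{\it Proof:} By (F1), such a map is a combination of pairings of the indices. A
pairing that joins two of the $r$ skew indices gives zero. So each of these $r$
indices must be joined to a different one of the remaining indices, of which
there are at most $q+2k$. If $r=q+2k$, all such pairings agree up to sign.
$\Box$

\subsection{Derivation of Proposition \ref{easy}.}

By (\ref{nabla}), $\Div$ is the sum of $\bd$ and of terms that raise the
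curvature degree. By Lemma \ref{lead}, it suffices to show that
$H_i(\Sym^k\cR\otimes\Lambda^q\fm)^O=0$ for all $i\ge1$ and $k,q\ge0$. The module
in question is a direct summand of $\cR^{\otimes k}\otimes\fm^{\otimes q}$. We
apply Lemma \ref{shift} to one factor at a time, using (\ref{seqm}) and
(\ref{seqR}), and find
$$H_i(\cR^{\otimes k}\otimes\fm^{\otimes q})\cong
H_{i+2k+q}\big((\fe^*)^{\otimes k}\big).$$
Since $i+2k+q>2k$, (F3) and Lemma \ref{count} show that
$\Lambda^{i+2k+q}V\otimes(\fe^*)^{\otimes k}$ contains no non-zero invariant.
$\Box$

\section{The harder claim: Proof of Proposition \ref{hard}.}\label{sechard}

\subsection{Technical tools: The operators $K_a$.}

The field $X_a$ of (\ref{Xa}) acts on perturbations of the flat conformal
structure by $h\mapsto\cL_{X_a}h+2x_ah$. This operator sends $fg_0$ to
$(X_af)g_0$, and it sends $\cL_Yg_0$ to $\cL_{[X_a,Y]}g_0-2(Yx_a)g_0$. Its
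transpose therefore preserves $\cW$.

\begin{definition}
Let $K_a:\cW_w\to\cW_{w-1}$ be given by
$\langle K_at,h\rangle=\langle t,\cL_{X_a}h+2x_ah\rangle$.
\end{definition}

The map $e_a\otimes t\mapsto K_at$ is $O$-equivariant. Written out,
\begin{equation*}
\begin{split}
(\cL_{X_a}h+2x_ah)_{bc}={}&\tfrac12|x|^2\partial_ah_{bc}-x_ax_e\partial_eh_{bc}
+x_bh_{ac}+x_ch_{ab}\\
&-\delta_{ab}x_eh_{ec}-\delta_{ac}x_eh_{eb}.
\end{split}
\end{equation*}
Let $t\in\cW_w$, and put $v_c=D_bt_{bc}$ and $D^2=D_eD_e$. Transposing gives
\begin{equation}\label{K}
\begin{split}
(K_at)_{bc}={}&\tfrac12\xi_aD^2t_{bc}-(w-1)D_at_{bc}
+\delta_{ab}v_c+\delta_{ac}v_b\\
&-D_bt_{ac}-D_ct_{ab}.
\end{split}
\end{equation}
Applying this formula to $t$ and to $\xi_bt$, we obtain
\begin{equation}\label{KP}
[K_a,\xi_b]\,t=-w\,\delta_{ab}\,t+M_{ab}t,
\end{equation}
where $M_{ab}=-M_{ba}$ is the action of an infinitesimal rotation:
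$$(M_{ab}t)_{cd}=(\xi_aD_b-\xi_bD_a)t_{cd}+\delta_{ac}t_{bd}-\delta_{bc}t_{ad}
+\delta_{ad}t_{cb}-\delta_{bd}t_{ca}.$$

\subsection{Reduction to the main algebraic Proposition.}

Write $\theta_a$ for $\xi_a\in\fm$ regarded as a generator of $\cB$, so that
$\theta_a(\phi)=\nabla_a\phi$. The $\theta_a$ generate a copy of $\Lambda V$, and
$$\cB=\Lambda V\otimes\Sym\cR\otimes\Lambda\fm^2 .$$
Extend $K_a$ to $\Sym\cW$ as a derivation, and let $\kappa=\theta_aK_a$ act on
the subalgebra $\Lambda V\otimes\Sym\cW$ of $\cB$. For fixed $q$, put
$$C_k^j=\big(\Lambda^qV\otimes\Lambda^jV\otimes(\Sym^k\cW)_{n-q-j}\big)^O
\subset\Omega_q^j .$$
Here $\Lambda^jV$ is the factor generated by the $\theta_a$.

\begin{proposition}\label{alg}
For $1\le q\le m-1$ and $k\ge0$, the sequence
$C_k^{q-1}\xrightarrow{\kappa}C_k^q\xrightarrow{\kappa}C_k^{q+1}$ is exact.
\end{proposition}

To derive Proposition \ref{hard} from this, we need the leading part of $\bs$.
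Define the {\it length} of a monomial in $\cB$ to be its number of factors from
$\cR$ and $\fm^2$. The factors $\theta_a$ are not counted.

\begin{lemma}\label{leading}
\begin{enumerate}
\item[(a)] $\bs\theta_a=0$.
\item[(b)] For $u\in\fm^2$, $\bs u$ has no term of length zero, and each of its
terms of length one contains a factor $\theta_a$.
\item[(c)] For $t\in\cR$ there are $t^a\in\cR$ with
$\bs t=2\tr t+\theta_at^a+(\text{length}\ge2)$, where $\tr t\in\fm^2$. If
$t\in\cW$, then $t^a=K_at$.
\end{enumerate}
\end{lemma}

{\it Proof:} Claim (a) holds because $\cB^2_1=0$.

Each term of $\bs u$ has two factors from $\fm$, so a term of length at most one
contains some $\theta_a$. A term of length zero has weight $2$. Such terms define
an equivariant map $S_2=\Sym^2V\to\Lambda^2V$, which must vanish. This proves
(b).

Each term of $\bs t$ has one factor from $\fm$ and weight at least $2$. So there
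are no terms of length zero, and those of length one lie in $\fm^2$ or have the
form $\theta_at^a$. We find the former by taking $g=g_0$. By (\ref{first}),
$(\bs t)_{g_0}(\phi)=\langle t,2\phi g_0\rangle=\langle2\tr t,\phi\rangle$.

Now let $t\in\cW$, and take $g=g_0+\epsilon h$ with $h\in\cN$. Then
$$(\bs t)_g(x_a)=\epsilon\langle t^a,h\rangle+O(\epsilon^2).$$
The local flow $\psi_\tau$ of $X_a$ fixes the origin and the standard frame. It
satisfies $\psi_\tau^*g_0=e^{-2\sigma_\tau}g_0$, where $\sigma_\tau(0)=0$,
$\sigma_0=0$ and $\partial_\tau\sigma_\tau|_{\tau=0}=x_a$. Hence
$$\psi_\tau^*\big(e^{2\sigma_\tau\circ\psi_\tau^{-1}}g\big)
=g_0+\epsilon\,e^{2\sigma_\tau}\psi_\tau^*h .$$
Evaluate $t$ on both sides and differentiate at $\tau=0$. By naturality, the left
side gives $(\bs t)_g(x_a)$. By (\ref{first}), the right side gives
$\epsilon\langle K_at,h\rangle+O(\epsilon^2)$. So $t^a=K_at$, by Lemma
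\ref{lin}(a). $\Box$

\medskip
{\it Proposition \ref{hard} follows from Proposition \ref{alg}:} By Lemma
\ref{leading}, $\bs$ never lowers the length. Let $\bs'$ be its
length-preserving part. By Lemma \ref{lead}, it suffices to prove that $\bs'$ is
exact at $\Omega_q^q$.

Lemma \ref{leading} also shows that $C^\bullet=\bigoplus_kC_k^\bullet$ is a
subcomplex of $(\Omega_q^\bullet,\bs')$, on which $\bs'=\kappa$. This subcomplex
is exact at $C^q$ by Proposition \ref{alg}. It remains to see that the quotient
$\Omega_q^\bullet/C^\bullet$ is exact.

Grade the quotient by the number of factors $\theta_a$. By Lemma \ref{leading}
once more, $\bs'$ is the sum of terms that raise this number and of the
derivation $\bs_0$ defined by
$$\bs_0t=2\tr t\quad(t\in\cR),\qquad \bs_0u=0\quad(u\in\fm).$$
Choose a graded $O$-invariant complement $\cR'$ to $\cW$ in $\cR$. Then
$$\cB=(\Lambda V\otimes\Sym\cW)\otimes(\Sym\cR'\otimes\Lambda\fm^2).$$
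On the first factor $\bs_0$ vanishes. By Lemma \ref{lin}(c), $\bs_0$ maps $\cR'$
isomorphically onto $\fm^2$. So the second factor is a polynomial de Rham
complex, and it is exact modulo constants. Thus $\bs_0$ is exact on
$\cB/(\Lambda V\otimes\Sym\cW)$. This remains true when we fix the weight,
tensor with $\Lambda^qV$ and take invariants. By Lemma \ref{lead}, $\bs'$ is
exact on $\Omega_q^\bullet/C^\bullet$. $\Box$

\subsection{Proof of the main algebraic Proposition.}

We first construct a bilinear form for which $K_a$ is adjoint to $\xi_a$. The
following computation is what makes it nondegenerate.

\begin{lemma}\label{sing}
Let $t\in\cW_w$ with $2<w<n$. If $K_at=0$ for all $a$, then $t=0$.
\end{lemma}

{\it Proof:} We contract (\ref{K}) in three ways. Differentiating
$\xi_at_{ac}=0$ gives $\xi_aD_bt_{ac}=-t_{bc}$ and $\xi_aD^2t_{ac}=-2v_c$. Since
$t$ is also trace-free,
$$0=(K_at)_{ac}=(n-w)\,v_c .$$
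So $v=0$. Using this, we find
$$0=D_a(K_at)=\tfrac12(n+w-2)D^2t-(w-1)D^2t=\tfrac12(n-w)D^2t .$$
So $D^2t=0$. Finally,
$$0=\xi_a(K_at)=-w(w-1)t+2t=-(w-2)(w+1)\,t .$$
So $t=0$. $\Box$

\begin{lemma}\label{form}
There are symmetric $O$-invariant bilinear forms $B$ on the spaces $\cW_w$ such
that
\begin{equation}\label{adj}
B(\xi_ay,z)=B(y,K_az)\qquad\text{for } y\in\cW_{w-1},\ z\in\cW_w .
\end{equation}
They can be chosen nondegenerate for all $w<n$.
\end{lemma}

{\it Proof:} On $\cW_2$ take any invariant inner product. Since $\cW_1=0$,
(\ref{adj}) holds for $w=2$. Let $w\ge3$, and assume that $B$ has been
constructed in lower weights. By Lemma \ref{lin}(c), any $y,z\in\cW_w$ can be
written as $y=\xi_ay^a$ and $z=\xi_bz^b$, with $y^a,z^b\in\cW_{w-1}$.

Infinitesimal rotations are skew for $B$. So by (\ref{KP}), the operators
$[K_a,\xi_b]$ and $[K_b,\xi_a]$ are adjoint on $\cW_{w-1}$. Therefore
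\begin{equation*}
\begin{split}
B(y^a,K_az)&=B(y^a,\xi_bK_az^b)+B(y^a,[K_a,\xi_b]z^b)\\
&=B(\xi_aK_by^a,z^b)+B([K_b,\xi_a]y^a,z^b)=B(K_by,z^b).
\end{split}
\end{equation*}
The first expression does not depend on the choice of the $z^b$, and the last
does not depend on the choice of the $y^a$. We define $B(y,z)$ to be their common
value. This form is symmetric and invariant, and it satisfies (\ref{adj}).

Suppose that $w<n$ and that $z$ is orthogonal to $\cW_w$. By (\ref{adj}), each
$K_az$ is orthogonal to $\cW_{w-1}$, so it vanishes by induction. Lemma
\ref{sing} gives $z=0$. $\Box$

\medskip
Next comes the statement about Koszul homology that is dual to Proposition
\ref{alg}.

\begin{lemma}\label{koszulW}
For $q,k\ge1$ we have $\big(\Lambda^qV\otimes H_q(\cW^{\otimes k})\big)^O=0$.
\end{lemma}

{\it Proof:} Put $r=q+2k$. By Lemma \ref{shift} and (\ref{seqW}),
$H_q(\cW^{\otimes k})\cong H_r((\fc^*)^{\otimes k})$. This is zero if $r>n$, so
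assume $r\le n$. We regard the invariants in
$\Lambda^qV\otimes\Lambda^rV\otimes(\fc^*)^{\otimes k}$ as equivariant maps
$\Lambda^qV\otimes\fc^{\otimes k}\to\Lambda^rV$. By (F3) and Lemma \ref{count},
they are the multiples of the single map
$$\gamma(\alpha;Y_1,\dots,Y_k)=\alpha\wedge\rho(Y_1)\wedge\dots\wedge\rho(Y_k),$$
where $\rho(Y)=dY^\flat(0)\in\Lambda^2V$ is the rotational part of $Y$. It
suffices to show that $\gamma$ is not a cycle. We have
$$(\bd\gamma)(\alpha;Y_1,\dots,Y_k)=\sum_{j=1}^k\iota_a\,
\gamma(\alpha;Y_1,\dots,\partial_aY_j,\dots,Y_k).$$
Take $Y_1=X_b$, and let $Y_2,\dots,Y_k$ be rotations. Then
$\rho(\partial_aY_1)=2e_a\wedge e_b$, while $\rho(\partial_aY_j)=0$ for $j\ge2$.
Put $\eta=\alpha\wedge\rho(Y_2)\wedge\dots\wedge\rho(Y_k)\in\Lambda^{r-2}V$. Then
$$(\bd\gamma)(\alpha;Y_1,\dots,Y_k)=2\,\iota_a(e_a\wedge e_b\wedge\eta)
=2(n-r+1)\,e_b\wedge\eta .$$
Since $r\le n$, we can choose $b$, $\alpha$ and the rotations so that this is not
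zero. $\Box$

\medskip
{\it Proof of Proposition \ref{alg}:} If $k=0$, then $C_0^q=0$, because
$n-2q>0$. Let $k\ge1$.

Declare different weights in $\cW$ to be orthogonal. Together with the standard
inner products on exterior powers, $B$ then defines a symmetric bilinear form on
the finite-dimensional space
$$\Lambda^qV\otimes\Lambda^jV\otimes(\cW^{\otimes k})_{n-q-j}.$$
For $j\ge q-1$ we have $n-q-j\le n-2q+1<n$, so this form is nondegenerate by
Lemma \ref{form}. The space $C_k^j$ is the subspace fixed by $O$ and by the
permutations of the $k$ factors. Averaging over these groups is a self-adjoint
projection, so the form remains nondegenerate on $C_k^j$.

By (\ref{adj}), the adjoint of $\kappa=\theta_aK_a$ is the Koszul differential
$\bd=\iota_a\otimes\xi_a$, with $\iota_a$ acting on the factor $\Lambda^jV$. The
sequence in Proposition \ref{alg} is therefore dual to
$$C_k^{q+1}\xrightarrow{\bd}C_k^q\xrightarrow{\bd}C_k^{q-1}.$$
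The homology of this sequence is a direct summand of
$(\Lambda^qV\otimes H_q(\cW^{\otimes k}))^O$, which vanishes by Lemma
\ref{koszulW}. $\Box$

\section{Appendix: The linearized curvature.}

{\it Proof of Lemma \ref{lin}:} (a) Renaming $\xi$ as $x$ identifies $\cR$ with
$\cN$. It turns the pairing into a positive definite inner product, since
distinct monomials are orthogonal and
$\langle\xi^\alpha,x^\alpha\rangle=\alpha!$.

(b) Let $\dot R_{abcd}$ be the functional
$h\mapsto\frac{d}{d\epsilon}|_{\epsilon=0}R_{abcd}(g_0+\epsilon h)(0)$. It
annihilates every $\cL_Yg_0$, so it lies in $\cR_2$. The linearizations of the
components of $\nabla^{(j)}R$ are the elements $\xi^\alpha\dot R_{abcd}$ with
$|\alpha|=j$. Suppose that $h\in\cN$ is annihilated by all of these. Applying
(F2) to $g_0+\epsilon h$, to first order in $\epsilon$, gives $h=0$. By (a), the
$\xi^\alpha\dot R_{abcd}$ span $\cR$.

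(c) Define $\dot W_{abcd},\dot A_{ab}\in\cR_2$ in the same way from the Weyl and
Schouten tensors. Their conformal transformation laws say that
$$\tr(\dot W_{abcd})=0,\qquad 2\tr(\dot A_{ab})=-\xi_a\xi_b .$$
Let $\cW'\subset\cW$ be the submodule generated by the $\dot W_{abcd}$. The
curvature tensor is determined linearly by the Weyl and Schouten tensors. So by
(b), $\cR/\cW'$ is spanned by the classes of
\begin{equation}\label{span}
\xi_{a_3}\cdots\xi_{a_l}\dot A_{a_1a_2},\qquad l\ge2 .
\end{equation}
The contracted Bianchi identity expresses
$(n-3)(\xi_a\dot A_{bc}-\xi_b\dot A_{ac})$ as a divergence of $\dot W$. Since
$n\ge4$, the class of (\ref{span}) is thus symmetric in $a_1,\dots,a_l$. Hence
$\cR/\cW'$ has a spanning set indexed by the monomials of degree at least $2$,
and $-2\tr$ sends each of its elements to the corresponding monomial. It follows
that $\tr:\cR/\cW'\to\fm^2$ is bijective, and in particular $\cW=\cW'$. $\Box$

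\end{document}
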